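\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\tri{\mathcal{T}}
\def\std{\mathcal{S}}
\def\hon{\mathcal{H}}
\def\cub{\mathcal{C}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\HH{\mathbb{H}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Locally minimal triangulations]{Locally minimal triangulations for an infinite family of hyperbolic 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

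\begin{abstract}
Minimal triangulations of 3--manifolds are studied, and searched for, by means of local modifications. This paper proves that local modifications can fail by a linear margin. There are $\varepsilon>0$ and infinitely many closed hyperbolic 3--manifolds, each having a one-vertex triangulation with $t$ tetrahedra, such that the complexity is at most $(1-\varepsilon)t$, but no sequence of Pachner moves reaches a smaller one-vertex triangulation without exceeding $(1+\varepsilon)t$ tetrahedra. A barrier of linear height also separates two minimal ideal triangulations of each member of an explicit family of cusped manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The complexity $c(M)$ of a closed, irreducible 3--manifold $M$ is the least number of tetrahedra in a pseudo-simplicial triangulation of $M$. Jaco, Rubinstein and Tillmann \cite{JRT} gave the first infinite family of closed manifolds for which it is known, including the lens spaces $L(2n,1)$. Hobkirk and Spreer \cite{HS} recently added the lens spaces $L(3n,1)$, and Lackenby and Purcell \cite{LP} determined the complexity of every lens space up to a universal factor. The argument in \cite{JRT} starts from a local principle: a minimal triangulation contains no configuration that could be replaced by a smaller one. Upper bounds are usually found by the same principle, applying Pachner moves until no further progress is made. One would therefore like to know how far local minimality can be from minimality.

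Any two one-vertex triangulations of $M$ with at least two tetrahedra are related by 2--3 and 3--2 moves, by a theorem of Matveev and Piergallini \cite{Mat}. It may be necessary to add tetrahedra before any can be removed, and the number added is called the \emph{excess height}. In an exhaustive census with up to nine tetrahedra, Burton \cite{Bur} found that excess height two always suffices to simplify a non-minimal triangulation, and he raised the question of whether such bounds persist. See \cite{Hard} for recent examples that resist the standard heuristics. To our knowledge, no unbounded lower bound on the excess height has been proved in dimension three. This paper gives a linear one.

\begin{theorem}\label{thm:closed}
There is a constant $\varepsilon>0$ such that, for infinitely many $t$, some closed, orientable hyperbolic 3--manifold $M$ has a one-vertex triangulation $\tri$ with $t$ tetrahedra and the following properties.
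\begin{enumerate}
\item $c(M)\le(1-\varepsilon)t$.
\item Every sequence of Pachner moves from $\tri$ to a one-vertex triangulation with fewer than $t$ tetrahedra passes through a triangulation with more than $(1+\varepsilon)t$ tetrahedra.
\end{enumerate}
Moreover, (2) remains true if each move is allowed to exchange as many as $t/20$ tetrahedra.
\end{theorem}

Minimal triangulations of these manifolds have one vertex \cite{JR}, so (2) applies to every route from $\tri$ to a minimal triangulation. The minimal triangulations themselves may also be separated. Let $\OO=\Z[e^{i\pi/3}]$, and let $\Gamma(m)$ be the principal congruence subgroup of level $m$ in $\PSL_2(\OO)$.

\begin{theorem}\label{thm:cusped}
There is a constant $\varepsilon>0$ such that, for every positive multiple $m$ of four, the cusped manifold $\HH^3/\Gamma(m)$ has two minimal ideal triangulations with the following property. If $n$ is their number of tetrahedra, then every sequence of Pachner moves from one to an isomorphic copy of the other passes through a triangulation with more than $(1+\varepsilon)n$ tetrahedra.
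\end{theorem}

In Theorem~\ref{thm:closed} the manifold varies with $t$. We do not settle Burton's question for a fixed manifold, such as the 3--sphere or a lens space, and we do not compute $\varepsilon$. In dimensions four and higher, fixed manifolds exhibit much larger barriers, for reasons connected with unsolvable problems about groups \cite{Nab,LN}. For diagrams of split links, an unbounded number of additional crossings is known to be necessary \cite{LMS}. The method used here is different from these and has three ingredients.

First, a regular ideal cube can be cut into five regular ideal tetrahedra in two ways. This classical fact gives the manifolds $\HH^3/\Gamma(m)$ two competing triangulations; compare \cite{FGGTV}. They are described in Section~\ref{sec:cubes}.

Second, we show that a nearly minimal triangulation cannot be a mixture of the two when the cubes are arranged along an expander graph. Most tetrahedra in such a triangulation are almost regular, an idea that goes back to Gromov and Thurston and is developed in \cite{Jun,FFM}. This is recalled in Section~\ref{sec:models}. The difficulty is that almost regular tetrahedra might drift gradually away from a given pattern. We rule this out in Section~\ref{sec:dichotomy} with a convexity inequality, in the spirit of the Margulis functions used in homogeneous dynamics \cite{EM}.

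Third, in Section~\ref{sec:construction} we cut along a small totally geodesic surface and reglue, in a way that preserves the first triangulation and obstructs the second. We then pass to covers and fill the cusps, using the economical filling that appears in \cite{FFM}. The second pattern survives on most of the resulting closed manifold, but it can no longer be completed efficiently. The theorems are deduced in Section~\ref{sec:main}.

\section{Triangulations, cubes and congruence manifolds}\label{sec:cubes}

This section fixes notation and describes the two subdivisions, together with the expansion properties of the graphs that record how the cubes meet.

\subsection{Triangulations and moves}

Let $M=\HH^3/\Gamma$ be an oriented hyperbolic 3--manifold of finite volume. Put $\|M\|=\vol(M)/v_3$, where $v_3$ is the volume of the regular ideal tetrahedron. Triangulations are pseudo-simplicial, as in \cite{JRT}, and come with a homeomorphism to $M$. If $M$ has cusps, we triangulate its end compactification, and each cusp is a vertex. The number of tetrahedra in $\tri$ is denoted $|\tri|$.

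The vertices of the lifted triangulation $\widetilde\tri$ are points of $\overline{\HH}{}^3$, with cusps lifting to parabolic fixed points. Each tetrahedron of $\widetilde\tri$ thus determines an \emph{oriented quadruple}: four points, ordered up to an even permutation. Its convex hull is the associated \emph{straight tetrahedron}, which has a signed volume. We use two standard facts; see \cite{FFM}, and \cite{Fra} for the cusped case.
\begin{enumerate}
\item[(V1)] Counted with signs, the straight tetrahedra cover almost every point exactly once. In particular, the signed volumes of the tetrahedra of $\tri$ sum to $\vol(M)$.
\item[(V2)] A straight tetrahedron has volume at most $v_3$. If the signed volumes of a sequence tend to $v_3$, then, after applying orientation preserving isometries, the vertices tend to those of a positively oriented regular ideal tetrahedron.
\end{enumerate}
Hence $|\tri|\ge\|M\|$. We call $\tri$ \emph{$\beta$--tight} if $|\tri|\le(1+\beta)\|M\|$.

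Two triangulations of $M$ differ by a \emph{move of size $k$} if, after discarding at most $k$ tetrahedra from each, the remaining ones can be matched so that matched tetrahedra have lifts with the same oriented quadruple. A Pachner move has size four. More generally, retriangulating a union of at most $k$ tetrahedra with at most $k$ tetrahedra is a move of size $k$. A sequence of Pachner moves between isomorphism classes can be realised by triangulations of $M$, starting from any representative of the first class.

\subsection{The two subdivisions of a cube}\label{sub:cubes}

Let $T$ be a regular ideal tetrahedron with centre $o(T)$. Its \emph{antipode} $T^*$ is its image under the point reflection in $o(T)$. The reflections of $T$ in its four faces are its \emph{face neighbours}. The geodesic through a vertex $v$ and $o(T)$ is perpendicular to the face opposite $v$, so the new vertices of the face neighbours are the vertices of $T^*$. Thus $T$ and its face neighbours fill a regular ideal cube. The same cube is filled by $T^*$ and its face neighbours. On each square face, one diagonal is an edge of $T$ and the other is an edge of $T^*$.

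Let $r_1,\dots,r_6$ be the reflections in the faces of this cube. Each edge of $T$ lies in three of the five tetrahedra, with $T$ in the middle. So $r_jT$ is reached from $T$ by three successive face reflections around one of its edges; we say that it is \emph{opposite} $T$ across that edge. The same holds for $r_jT^*$ and $T^*$, and $(r_jT)^*=r_jT^*$.

Let $\hon$ be the tiling of $\HH^3$ by regular ideal tetrahedra that contains the tile with vertices $0,1,e^{i\pi/3},\infty$. Its edges have degree six. It is preserved by $\PGL_2(\OO)$, which is transitive on its faces. The subgroup $\Lambda=\PSL_2(\OO)$ is transitive on its ideal vertices.

Reduction modulo $2$ colours the ideal vertices with the five points of $\mathbb P^1(\F_4)$. The five vertices of two adjacent tiles have five different colours: this is clear for the face $(0,1,\infty)$, and follows in general by transitivity. Give each tile the colour that is missing from its vertices. Then a tile has exactly one face neighbour of each other colour, and opposite tiles have the same colour. It follows that the cubes around the tiles of any one colour form a face-to-face tiling of $\HH^3$.

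The \emph{cube graph} $\cub$ has the tiles of $\hon$ as vertices, with opposite tiles joined by an edge. It is 6--regular and has one component $\cub_i$ for each colour $i$.

If $\Gamma<\Lambda$ is torsion-free and of finite index, then $\hon$ descends to the \emph{regular triangulation} of $\HH^3/\Gamma$, which is minimal by (V1) and (V2). If also $\Gamma<\Gamma(2)$, then the colours descend. Replacing the subdivision of every cube of colour $0$ by the other subdivision then gives a second minimal triangulation, the \emph{flipped triangulation}. We will use subgroups of $\Gamma(4)$, which is torsion-free.

\subsection{Expansion}

A finite graph $X$, possibly with loops and multiple edges, is an \emph{$h$--expander} if at least $h|U|$ edges leave every set $U$ of at most half of its vertices. We use the Selberg property of $\Lambda$ \cite{Sar,Clo}, in the following form \cite{Lub}. For each finite generating set of $\Lambda$ there is a constant $\tau>0$ with this property: in a unitary representation that factors through some $\Lambda/\Gamma(m)$ and has no non-zero invariant vector, each unit vector is moved a distance at least $\tau$ by some generator.

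From now on, $k$ denotes an odd prime with $k\equiv2\pmod 3$ whenever it appears as a level. Then $Q_k=\Lambda/\Gamma(k)$ is the group $\PSL_2(\F_{k^2})$, and the least dimension of its non-trivial representations tends to infinity with $k$.

\begin{lemma}\label{lem:expand}
\begin{enumerate}
\item There is a constant $h_0>0$ such that, for every normal congruence subgroup $\Delta$ of $\Lambda$ contained in $\Gamma(4)$, both $\cub_0/\Delta$ and the dual graph of $\hon/\Delta$ are $h_0$--expanders.
\item Let $\Gamma<\Gamma(2)$ be torsion-free and of finite index. There is a constant $h_1>0$ such that, for all large $k$, the group $\Gamma$ maps onto $Q_k$ and $\cub_0/(\Gamma\cap\Gamma(k))$ is an $h_1$--expander.
\end{enumerate}
\end{lemma}

\begin{proof}
Uniform expansion of graphs of bounded degree is preserved by uniform quasi-isometries. The graphs in (1) are uniformly quasi-isometric to the Cayley graphs of the groups $\Lambda/\Delta$, so (1) follows from the Selberg property.

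For (2), it suffices in the same way to show that $\Gamma$ has a uniform spectral gap in the non-trivial irreducible representations of $Q_k$ for large $k$. If not, there are such representations $\pi_k$, for infinitely many $k$, with unit vectors $\xi_k$ that are asymptotically invariant under each element of $\Gamma$. Let $P_k$ be the sum of the orthogonal projections onto the lines spanned by $\pi_k(s)\xi_k$, where $s$ runs over representatives of $\Lambda/\Gamma$. Then $P_k$ has bounded trace, has Hilbert--Schmidt norm at least one, and is asymptotically invariant under conjugation by each element of $\Lambda$. Since $\dim\pi_k\to\infty$, its trace-free part has norm bounded away from zero. By Schur's lemma, the conjugation representation on trace-free operators has no non-zero invariant vector. This contradicts the Selberg property.
\end{proof}

\section{Tetrahedra in tight triangulations}\label{sec:models}

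We attach a regular ideal tetrahedron to most tetrahedra of a tight triangulation, and show that neighbouring ones fit together almost as they do in $\hon$.

\subsection{Displacement}

Let $G=\PSL_2(\mathbb C)$ and let $o\in\HH^3$ be the fixed point of $\mathrm{SU}(2)$. For a $2\times2$ matrix $Y$ and a point $p=go$, let $\|Y\|_p$ be the Hilbert--Schmidt norm of $g^{-1}Yg$. For $g\in G$ put
\[
|g|_p=\|g-g^{-1}\|_p,
\]
using either lift to $\SL_2(\mathbb C)$. The matrix $g-g^{-1}$ is twice the trace-free part of $g$. Hence $g\mapsto|g|_p$ is proper and vanishes only at the identity. For regular ideal tetrahedra $T,T'$ define
\[
d(T,T')=\min\{\,|g|_{o(T)} : g\in G,\ gT=T'\,\}.
\]
This function is continuous, symmetric and $G$--invariant. It is proper in each variable, vanishes only if $T=T'$, and satisfies $d(T^*,T'^*)=d(T,T')$. We say that $T$ and $T'$ are \emph{within $\zeta$} if $d(T,T')\le\zeta$. No triangle inequality will be needed.

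Let $\lambda$ be the distance between the centres of two adjacent cubes.

\begin{lemma}\label{lem:convex}
There is a constant $\kappa>0$ such that the following holds. Let $p=o(T)$ and $p_j=r_jp$, and let $g\neq1$. Then
\[
\bigl|\log|g|_{p_j}-\log|g|_p\bigr|\le\lambda
\qquad\text{and}\qquad
\frac16\sum_{j=1}^6\log|g|_{p_j}\ge\log|g|_p+\kappa.
\]
\end{lemma}

\begin{proof}
We prove this for $\|Y\|$ in place of $|g|$, where $Y$ is any non-zero trace-free matrix. The points $p_j$ lie in pairs on three geodesics through $p$, at parameters $s=\pm\lambda$. Conjugate so that $p=o$ and one of these geodesics has endpoints $0$ and $\infty$. Along it,
\[
\|Y\|_s^2=a_+e^{2s}+a_0+a_-e^{-2s},
\]
where $a_\pm\ge0$ come from the off-diagonal entries and $a_0\ge0$ from the diagonal. This gives the first inequality.

The Cauchy--Schwarz inequality gives $\|Y\|_\lambda\|Y\|_{-\lambda}\ge\|Y\|_0^2$, with equality only if just one of $a_+,a_0,a_-$ is non-zero. In that case every eigenline of $Y$ is an endpoint of the geodesic. This cannot happen for two of the three geodesics. So the second inequality holds strictly with $\kappa=0$, and compactness of the sphere $\|Y\|_p=1$ gives a uniform $\kappa>0$.
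\end{proof}

The \emph{marked points} of $T$ are $o(T)$ and the centres of the four face neighbours of $T^*$. The latter lie on the rays from $o(T)$ to the vertices of $T$, so all five are in the interior of $T$. Fix $\rho>0$ such that the closed balls of radius $4\rho$ about the marked points are disjoint and lie in the interior of $T$. Then fix $\delta_*$ with $0<\delta_*<d(T,T^*)$ so small that
\begin{equation}\label{eq:small}
|g|_{o(T)}\le2e^\lambda\delta_*\quad\Longrightarrow\quad
\begin{cases}
d(T,gT)=|g|_{o(T)},\ \text{and}\\
g\text{ moves each marked point by less than }\rho/2.
\end{cases}
\end{equation}

\subsection{Models}

Work in the ball model, and let $(v_0,\dots,v_3)$ be a positive ordering of the vertices of a regular ideal tetrahedron $T_0$ centred at the origin. For an oriented quadruple $x=(x_0,\dots,x_3)$ put
\[
\eta(x)=\inf_{g\in G}\ \max_i|g^{-1}x_i-v_i|,
\]
using Euclidean distance. Recall that a sequence leaving every compact subset of $G$ has a subsequence which converges to a constant map, locally uniformly on the complement of one point of $\overline{\HH}{}^3$. Consequently:
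\begin{enumerate}
\item[($*$)] the isometries which take three points near distinct vertices of $T_0$ to three points near distinct vertices of $T_0$ form a relatively compact set.
\end{enumerate}
In particular, the infimum is attained when it is small.

Fix a small constant $\eta_*>0$, and call $x$ \emph{round} if $\eta(x)<\eta_*$. For each round quadruple choose a minimiser $g$, once and for all and $\Gamma$--equivariantly, and call $\bar x=gT_0$ its \emph{model}. The \emph{centre} of $x$ is $o(\bar x)$. We take $\eta_*$ so small that the straight tetrahedron of a round quadruple is positively oriented and contains the balls of radius $3\rho$ about the marked points of its model. These terms are applied to tetrahedra of $\widetilde\tri$ through their quadruples, and to tetrahedra of $\tri$ through their lifts.

A round tetrahedron of $\widetilde\tri$ is \emph{isolated} if the ball of radius $\rho$ about its centre is not contained in the straightening of any other round tetrahedron of $\widetilde\tri$. No other round tetrahedron then has its centre within distance $\rho$ of this centre.

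\begin{definition}
A tetrahedron $\sigma$ of $\widetilde\tri$ is \emph{$\zeta$--good} if the following hold.
\begin{enumerate}
\item[(G1)] Every tetrahedron at most three steps from $\sigma$ in the dual graph is round and isolated.
\item[(G2)] For each path of at most three steps from $\sigma$, the model of the last tetrahedron is within $\zeta$ of the tetrahedron obtained from $\bar\sigma$ by the corresponding face reflections.
\item[(G3)] The four vertices opposite $\sigma$ in the adjacent tetrahedra, oriented as the central tetrahedron of the second subdivision of a cube, form a round quadruple whose model is within $\zeta$ of $\bar\sigma^*$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
Given $\zeta,\alpha>0$, there is a constant $\beta>0$ such that in every $\beta$--tight triangulation of any $M$, all but at most $\alpha\|M\|$ tetrahedra are $\zeta$--good.
\end{lemma}

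\begin{proof}
Let $\eta>0$. By (V2) there is a constant $\theta>0$ such that $\eta(\sigma)<\eta$ whenever the signed volume of $\sigma$ exceeds $v_3-\theta$. By (V1), at most $\beta v_3\|M\|/\theta$ tetrahedra have signed volume at most $v_3-\theta$.

Let $\mu$ be the number of positively oriented straight tetrahedra covering a point of $M$, counted with multiplicity. Then $\mu\ge1$ almost everywhere, and $\int_M(\mu-1)\le\beta v_3\|M\|$. A round tetrahedron that is not isolated contains a ball of radius $\rho$ on which $\mu\ge2$. The number of these tetrahedra, times the volume of such a ball, is therefore at most
\[
\int_{\{\mu\ge2\}}\mu\le2\beta v_3\|M\|.
\]
At most $53$ tetrahedra lie within three steps of a given one. So, if $\beta$ is small, all but $\alpha\|M\|$ tetrahedra $\sigma$ have the property that every tetrahedron within three steps is isolated and has $\eta(\cdot)<\eta$.

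It remains to choose $\eta$ so that this property implies (G2) and (G3). Consider two adjacent tetrahedra, normalise the model of the first to be $T_0$, and let $\eta\to0$. By ($*$), the model of the second subconverges to a regular ideal tetrahedron having the corresponding face in common with $T_0$. The two tetrahedra induce opposite orientations on their common face, and both are positively oriented. So the limit is the face neighbour of $T_0$ across that face. Both (G2) and (G3) follow for small $\eta$.
\end{proof}

\section{A dichotomy for tight triangulations}\label{sec:dichotomy}

Throughout this section, $\std$ and $\tri$ are triangulations of the same manifold $M$. We regard $\std$ as a fixed reference, and ask which of its tetrahedra have their antipodes in $\tri$.

\subsection{Flipped tetrahedra}

Put
\[
D=\lambda+1,\qquad L=24D^2/\kappa,\qquad \delta=\delta_*e^{-L-D}.
\]
These are absolute constants. For a round, isolated tetrahedron $x$ of $\widetilde\std$ define
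\[
u(x)=\min\{\,d(\bar x^*,\bar\sigma):\sigma\text{ is a round tetrahedron of }\widetilde\tri\,\}.
\]
Put $u(x)=\infty$ for all other $x$, or if there is no such $\sigma$. This descends to a function on the tetrahedra of $\std$. If $u(x)\le\delta_*$, choose a minimiser $\sigma$, equivariantly, and call it the \emph{partner} of $x$. The \emph{flipped set} of $\tri$ is
\[
A(\tri)=\{\,x\in\std : u(x)\le\delta\,\}.
\]

By \eqref{eq:small}, two tetrahedra of $\widetilde\std$ with the same partner have centres less than $\rho$ apart. They are isolated, so they coincide. Hence \emph{distinct tetrahedra of $\std$ have distinct partners}. An element can leave the flipped set during a move only if its partner is discarded, and the same applies to the reverse move. This proves:

\begin{lemma}\label{lem:move}
For any set $X$ of tetrahedra of $\std$, a move of size $k$ on $\tri$ changes $|A(\tri)\cap X|$ by at most $k$. \qed
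\end{lemma}

\begin{lemma}\label{lem:indep}
Given $\alpha>0$, there is a constant $\beta>0$ such that, if $\std$ and $\tri$ are $\beta$--tight, then at most $\alpha\|M\|$ members of $A(\tri)$ share a face in $\std$ with a member of $A(\tri)$.
\end{lemma}

\begin{proof}
Let $x,x'$ be adjacent lifts of members of $A(\tri)$, with partners $\sigma,\sigma'$, and suppose that $x$ is $\delta$--good. The centre of the relevant face neighbour of $\bar x$ is a marked point of $\bar x^*$ other than its centre. By (G2) and three applications of \eqref{eq:small}, the centre of $\sigma'$ is within distance $3\rho/2$ of the corresponding marked point of $\bar\sigma$. Hence $\sigma'\ne\sigma$, and the straightening of $\sigma$ contains the ball of radius $\rho$ about the centre of $\sigma'$. So $\sigma'$ is not isolated.

Thus each $x'$ to be counted either is adjacent to a tetrahedron that is not $\delta$--good, or has a partner that is not isolated. Since partners are distinct, Lemma~\ref{lem:good} gives the result.
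\end{proof}

\subsection{The flipped set is small or large}

Let $X$ be a 6--regular graph whose vertices are some of the tetrahedra of $\std$. Call $X$ \emph{faithful at $x$} if the six edges of the tetrahedron $x$ have degree six in $\std$, and the six neighbours of $x$ in $X$, with multiplicity, are the tetrahedra three steps from $x$ around these edges.

\begin{proposition}\label{pro:dichotomy}
For every $h>0$ there is a constant $\beta>0$ with the following property. Suppose that $\std$ and $\tri$ are $\beta$--tight, and that $X$ is an $h$--expander with $|X|\ge\|M\|/10$ which is faithful at all but $\beta|X|$ vertices. Then
\[
|A(\tri)\cap X|<\tfrac13|X|\qquad\text{or}\qquad|A(\tri)\cap X|>\tfrac34|X|.
\]
\end{proposition}

\begin{proof}
Fix an integer $J>4/h$, and put
\[
b=\log\delta,\qquad a=b-JD,\qquad f=\max\{\log u,\ a-1\}.
\]
Let $\zeta>0$ be small, to be chosen in terms of $J$. Let $B$ be the set of vertices $x$ of $X$ such that $X$ is not faithful at $x$, or $x$ is not $\zeta$--good, or $x$ has a partner which is not $\zeta$--good. Once $\zeta$ is fixed, Lemma~\ref{lem:good} and the distinctness of partners allow us to make $|B|/|X|$ as small as we please by the choice of $\beta$.

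\emph{Step 1: Local inequalities.} Let $x\notin B$ satisfy $u(x)\le\delta_*$, and let $y_1,\dots,y_6$ be its neighbours in $X$. We claim that
\begin{equation}\label{eq:lip}
f(y_j)\le f(x)+D,
\end{equation}
and that, if $f(x)>a-1$, then
\begin{equation}\label{eq:sub}
|f(y_j)-f(x)|\le D\qquad\text{and}\qquad\frac16\sum_jf(y_j)\ge f(x)+\frac\kappa2.
\end{equation}

Work with lifts. Let $\sigma$ be the partner of $x$, and choose $g$ with $\bar\sigma=g\bar x^*$ and $u(x)=|g|_p$, where $p=o(\bar x)$. Let $r_j$ be the reflections in the faces of the cube of $\bar x$, and put $p_j=r_jp$. Since $x$ is good, $y_j$ is round and isolated, and $\bar y_j$ is within $\zeta$ of $r_j\bar x$. Since $\sigma$ is good, three steps around one of its edges lead to an isolated round tetrahedron $\sigma_j$ whose model is within $\zeta$ of
\[
gr_j\bar x^*=g(r_j\bar x)^*.
\]
We have $|g|_{p_j}\le e^\lambda\delta_*$, so \eqref{eq:small} gives $d((r_j\bar x)^*,g(r_j\bar x)^*)=|g|_{p_j}$. By invariance and uniform continuity on compact sets,
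\[
\bigl|\,d(\bar y_j^*,\bar\sigma_j)-|g|_{p_j}\bigr|\le\zeta',
\]
where $\zeta'$ depends only on $\zeta$ and tends to zero with it.

Assume that $\zeta'\le\delta_*$. By \eqref{eq:small}, any round tetrahedron of $\widetilde\tri$ whose model is at least as close to $\bar y_j^*$ as $\bar\sigma_j$ has its centre within distance $\rho$ of the centre of $\sigma_j$. It is therefore equal to $\sigma_j$. Hence
\[
\bigl|u(y_j)-|g|_{p_j}\bigr|\le\zeta'.
\]
If $\zeta'$ is sufficiently small compared with $e^{a-1}$, then \eqref{eq:lip} and \eqref{eq:sub} follow from Lemma~\ref{lem:convex}. We fix $\zeta$ accordingly.

\emph{Step 2: Few vertices have intermediate values.} We claim that
\begin{equation}\label{eq:band}
|\{x\in X: a\le f(x)\le b\}|\le|X|/12.
\end{equation}
Let $\phi$ be the continuous function that vanishes outside $[a-1,b+L]$, equals one on $[a,b]$, and is linear on the two remaining intervals. Let $F(s)=\int_{a-1}^s\phi$, and let $F_\infty$ be its maximum. Since $\phi'\ge-1/L$,
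\begin{equation}\label{eq:taylor}
F(s')\ge F(s)+\phi(s)(s'-s)-\frac{(s'-s)^2}{2L}.
\end{equation}
Let $B'$ consist of $B$ and its neighbours. For $x\notin B'$ we have
\begin{equation}\label{eq:mean}
\frac16\sum_jF(f(y_j))-F(f(x))\ge\frac\kappa2\,\phi(f(x))-\frac{D^2}{2L}.
\end{equation}
There are three cases to check. If $f(x)=a-1$, the left hand side is non-negative and $\phi(f(x))=0$. If $a-1<f(x)\le\log\delta_*$, use \eqref{eq:sub} and \eqref{eq:taylor}. If $f(x)>\log\delta_*=b+L+D$, then \eqref{eq:lip}, applied at $y_j$, shows that $f(y_j)\ge b+L$ for each $j$. In this case the left hand side and $\phi(f(x))$ both vanish.

Since $X$ is regular, the left hand side of \eqref{eq:mean} sums to zero over all $x\in X$. It is at least $-F_\infty$ at each vertex of $B'$. Therefore
\[
|\{x\in X:a\le f(x)\le b\}|\le\frac{D^2}{\kappa L}|X|+\Bigl(1+\frac{2F_\infty}{\kappa}\Bigr)|B'|.
\]
The first term is $|X|/24$. The second is at most $|X|/24$ if $\beta$ is small. This proves \eqref{eq:band}.

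\emph{Step 3: Expansion.} Suppose that $\frac13|X|\le|A(\tri)\cap X|\le\frac34|X|$. For $0\le i\le J$ let
\[
U_i=\{x\in X:f(x)\le a+iD\}.
\]
Then $U_J=A(\tri)\cap X$. By \eqref{eq:band}, each $U_i$ contains between one quarter and three quarters of the vertices. So at least $h|X|/4$ edges leave $U_i$. If $\beta$ is small, at most half of this number start in $B$. For $i<J$, the others end in $U_{i+1}$, by \eqref{eq:lip}. Hence $|U_{i+1}\setminus U_i|\ge h|X|/48$. Summing over $i$ gives
\[
|U_J\setminus U_0|\ge Jh|X|/48>|X|/12,
\]
contrary to \eqref{eq:band}.
\end{proof}

The threshold $\delta$ defining $A(\tri)$ does not depend on $h$. This allows us to apply the proposition to one flipped set and two graphs with very different expansion constants.

\section{Regluing and filling}\label{sec:construction}

We now construct the manifolds of Theorem~\ref{thm:closed}.

\subsection{Regluing along a geodesic surface}

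Lengths of slopes are measured on the cusp tori coming from the $\Lambda$--orbit of the horoball of height one at $\infty$. These horoballs have disjoint interiors, and $\hon$ cuts their boundaries into equilateral triangles of side one.

\begin{lemma}\label{lem:reglue}
For each $\gamma>0$ there is a constant $h_1>0$ such that, for all large $k$, there are two finite manifold covers $N$ and $N'$ of $\HH^3/\Lambda$ with the following properties. Their regular triangulations are assembled from the same set of $n$ tetrahedra, where $n\to\infty$ with $k$, and:
\begin{enumerate}
\item $N=\HH^3/\Delta$ for a normal congruence subgroup $\Delta<\Gamma(4)$;
\item at most $\gamma n$ face pairings of $N$ are not face pairings of $N'$;
\item the $2n/5$ tetrahedra that have colour $0$ or $1$ in $N$ form a component $X_1$ of the cube graph of $N'$, and $X_1$ is an $h_1$--expander;
\item in $N'$, each member of $X_1$ shares exactly one face with a member of $X_1$;
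\item every slope on a cusp of $N'$ has length at least $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be a large power of two, and let $W=\HH^3/\Gamma(m)$. Since $|\SL_2(\OO/m)|=\frac{15}{16}m^6$, the regular triangulation of $W$ has at least $m^6/30$ tetrahedra.

The vertical plane over $\R$ is a union of faces of $\hon$, permuted transitively by $\PSL_2(\Z)$. Its image $S$ in $W$ consists of at most $m^3$ faces. Complex conjugation induces an isometric involution of $W$ fixing $S$ pointwise, so $S$ is an embedded, totally geodesic surface. It is two-sided. Indeed, an element of $\SL_2(\OO)$ exchanging the two sides of the plane would have purely imaginary entries, hence entries in $\sqrt{-3}\,\Z$, and its determinant would be divisible by three.

If $S$ were separating, the involution would exchange its two sides. Each side would then contain half of the tetrahedra, contradicting Lemma~\ref{lem:expand}(1) for large $m$. Fix $m$ so that $S$ is non-separating and $30/m^3\le\gamma$.

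The translation $s(z)=z+1$ normalises $\Gamma(m)$, and preserves the plane and its sides. Cut $W$ along $S$ and reglue by $s$. The result $W'$ is a complete hyperbolic manifold, tiled by the same regular tetrahedra, with transition maps in $\Lambda$. So $W'=\HH^3/\Gamma'$ for a torsion-free subgroup $\Gamma'$ of finite index in $\Lambda$.

The colouring of $W$ is consistent on $W'\setminus S=W\setminus S$. On crossing $S$ in $W'$ it changes by the reduction of $s$ modulo $2$, which is an involution exchanging the colours $0$ and $1$. Since $S$ is non-separating, the image of $\Gamma'$ in $\PSL_2(\F_4)$ is generated by this involution.

Let $N$ and $N'$ be the quotients of $\HH^3$ by $\Gamma(m)\cap\Gamma(k)$ and $\Gamma'\cap\Gamma(k)$. For large $k$, both $\Gamma(m)$ and $\Gamma''=\Gamma'\cap\Gamma(2)$ map onto $Q_k$, by Lemma~\ref{lem:expand}(2). So $N\to W$ and $N'\to W'$ are the $Q_k$--covers defined by reducing the holonomy modulo $k$. They coincide over $W\setminus S$, which proves (1) and (2).

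Since $\Gamma''$ maps onto $Q_k$, some element of $\Gamma'\cap\Gamma(k)$ exchanges the colours $0$ and $1$. Therefore
\[
X_1=(\cub_0\cup\cub_1)/(\Gamma'\cap\Gamma(k))\cong\cub_0/(\Gamma''\cap\Gamma(k)),
\]
and (3) follows from Lemma~\ref{lem:expand}(2). Statement (4) holds in $\hon$, and hence in $N'$. Finally, a translation $z\mapsto z+w$ in $\Gamma(k)$ has $w\in k\OO$. As $\Gamma(k)$ is normal and $\Lambda$ is transitive on the ideal vertices, (5) follows.
\end{proof}

\subsection{Filling the cusps}

We use the following theorem of Futer, Kalfagianni and Purcell \cite[Theorem 1.1]{FKP}, together with geometrisation. If the cusps of a finite volume hyperbolic 3--manifold are filled along slopes of length at least $\ell>2\pi$, measured on disjoint cusp neighbourhoods, then the result is hyperbolic, and its volume is at least $(1-(2\pi/\ell)^2)^{3/2}$ times the original volume.

\begin{lemma}\label{lem:fill}
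Let $N'$ and $n$ be as in Lemma~\ref{lem:reglue}, and let $k\to\infty$. There is a closed hyperbolic Dehn filling $M$ of $N'$ with $\|M\|=n+o(n)$. It has a one-vertex triangulation $\std$ that consists of the $n$ tetrahedra of $N'$ and $o(n)$ others, and retains all but $o(n)$ of the face pairings of $N'$.
\end{lemma}

\begin{proof}
On each cusp torus choose a shortest closed geodesic. If it has length $\ell$ and the torus has area $a$, then $k\le\ell$ and $\ell^2\le2a/\sqrt3$, so $\ell\le2a/k$. The total area of the tori is $\sqrt3\,n$. Hence the total length of these curves is $O(n/k)$, and so is the number of cusps. Let $M$ be obtained by filling along them. By the theorem just quoted, $M$ is hyperbolic and $\|M\|\ge n-o(n)$.

Let $P$ be the special spine dual to the regular triangulation of $N'$. The cusp tori are tiled by regular hexagons, and two of these project onto each 2--cell of $P$. The lifts of a chosen geodesic to the plane are at least $\sqrt3\,\ell/2$ apart. So, for large $k$, it meets each hexagon in at most one arc, and it meets $O(\ell)$ hexagons. Project the curves to $P$ and put them in general position. Each 2--cell then contains at most two arcs, which we may assume cross at most once.

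Attach the meridian discs of the filling solid tori along the projected curves. The resulting polyhedron has a new vertex wherever a curve crosses an edge of $P$ and wherever two arcs cross. There are $O(n/k)$ such vertices. All its 2--dimensional strata are discs, and its complement in $M$ is one ball for each cusp. It is therefore dual to a triangulation of $M$. This contains the original tetrahedra, and retains each face pairing whose dual edge is not crossed by a curve.

It remains to reduce the number of vertices to one. As long as there is more than one, some face has two distinct vertices, and we insert an \emph{arch} there \cite{Mat,RST}. That is, we unglue the face and insert a single tetrahedron, two of whose faces are folded together, so as to identify these two vertices. The manifold is unchanged. Each arch adds one tetrahedron and interrupts one face pairing, and $O(n/k)$ arches suffice. Finally, $\|M\|\le|\std|=n+o(n)$.
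\end{proof}

\section{Main results and consequences}\label{sec:main}

\subsection{The cusped manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:cusped}]
Let $M=\HH^3/\Gamma(m)$, and let $\std$ and $\std'$ be its regular and flipped triangulations. Both are minimal, with $n=\|M\|$ tetrahedra. Since $[\Lambda:\Gamma(4)]=1920$ and tile stabilisers have order at most $12$, we have $n\ge160$.

The graph $X=\cub_0/\Gamma(m)$ has $n/5$ vertices, is faithful everywhere, and is an $h_0$--expander. Let $\varepsilon$ be the constant $\beta$ given by Proposition~\ref{pro:dichotomy} for $h=h_0$. By construction, $X\subseteq A(\std')$. On the other hand, $A(\std)$ is empty, by \eqref{eq:small} and the inequality $\delta<d(T,T^*)$.

We check that every triangulation $\tri$ of $M$ isomorphic to $\std$ also has empty flipped set. It is the image of $\std$ under a homeomorphism of $M$. By Mostow--Prasad rigidity, its straight tetrahedra are those of the image of $\std$ under an isometry. All the standard cusp neighbourhoods in $M$ have the same volume, because $\Gamma(m)$ is normal in $\Lambda$. So every isometry preserves the standard horoball packing. This packing determines $\hon$, whose tiles correspond to the quadruples of mutually tangent horoballs. Thus $\tri$ and $\std$ have the same straight tetrahedra, and $A(\tri)=\emptyset$.

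Along a sequence of Pachner moves from $\std'$ to a copy of $\std$, the number $|A\cap X|$ therefore falls from $|X|$ to zero. By Lemma~\ref{lem:move} it changes by at most four at each step. The interval $[\frac13|X|,\frac34|X|]$ has length $n/12>4$, so at some stage $|A\cap X|$ lies in this interval. By Proposition~\ref{pro:dichotomy}, the triangulation at that stage is not $\varepsilon$--tight. Sequences of moves between isomorphism classes can be reversed, so the other direction follows too.
\end{proof}

\subsection{The closed manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
The constants are chosen in the following order. Let $\beta_0\le1/100$ satisfy Proposition~\ref{pro:dichotomy} for $h=h_0$. Apply Lemma~\ref{lem:reglue} with $\gamma=\beta_0/1000$ to obtain $h_1$. Let $\beta_1\le\beta_0$ satisfy Proposition~\ref{pro:dichotomy} for $h=h_1$, and Lemma~\ref{lem:indep} for $\alpha=1/100$. Finally, let $k$ be large, and take $N$, $N'$, $M$ and $\std$ from Lemmas~\ref{lem:reglue} and~\ref{lem:fill}. Then $\std$ is $o(1)$--tight.

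We use two graphs on tetrahedra of $\std$. The first is $X_0=\cub_0/\Delta$, the colour $0$ component of the cube graph of $N$. It is an $h_0$--expander with $n/5$ vertices. The second is the $h_1$--expander $X_1$, which comes from $N'$. Its $2n/5$ vertices include those of $X_0$.

Call a face pairing of $N$ \emph{broken} if it is not present in $\std$. At most $(\gamma+o(1))n$ are broken. Call $x\in X_0$ \emph{intact} if no face pairing around any of its six edges is broken. A face has three edges, each of degree six, so all but $18(\gamma+o(1))n$ vertices of $X_0$ are intact. The graph $X_0$ is faithful at each intact vertex, and hence at all but $\beta_0|X_0|$ vertices. In the same way, $X_1$ is faithful at all but $o(n)$ vertices.

Say that a triangulation $\tri$ of $M$ is \emph{flipped} if $|A(\tri)\cap X_0|>\frac34|X_0|$.

\emph{Claim 1: There is a flipped one-vertex triangulation which is $\beta_0/2$--tight.}

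Each intact $x\in X_0$ is the centre of a cube formed by five tetrahedra of $\std$, and no two of these cubes have a tetrahedron in common. Give each of them its other subdivision. Where two such cubes meet along a square, both now use the other diagonal, so they still match. On each remaining square, layer one tetrahedron to restore the original diagonal. This gives a one-vertex triangulation $\std'$ of $M$. Each layered tetrahedron corresponds to an edge of $X_0$ ending at a vertex that is not intact, so
\[
|\std'|\le|\std|+108(\gamma+o(1))n\le(1+\beta_0/2)\|M\|.
\]
If $x$ is intact and $\delta$--good, then $x\in A(\std')$ by (G3). By Lemma~\ref{lem:good}, all but $o(n)$ tetrahedra of $\std$ are $\delta$--good. So $\std'$ is flipped.

\emph{Claim 2: No flipped triangulation is $\beta_1$--tight.}

Suppose that $\tri$ is $\beta_1$--tight. By Lemma~\ref{lem:reglue}(4), all but $o(n)$ members of $X_1$ fall into pairs that share a face in $\std$. Lemma~\ref{lem:indep} gives
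\[
|A(\tri)\cap X_1|\le\tfrac12|X_1|+\tfrac1{100}\|M\|+o(n)<\tfrac34|X_1|.
\]
Proposition~\ref{pro:dichotomy}, applied to $X_1$, improves this to
\[
|A(\tri)\cap X_1|<\tfrac13|X_1|=\tfrac23|X_0|.
\]
Hence $\tri$ is not flipped.

\emph{Claim 3: If two $\beta_0$--tight triangulations differ by a move of size at most $n/15$, and one is flipped, then so is the other.}

By Proposition~\ref{pro:dichotomy}, applied to $X_0$, a $\beta_0$--tight triangulation that is not flipped has $|A\cap X_0|<\frac13|X_0|$. The move would therefore change $|A\cap X_0|$ by more than $\frac5{12}|X_0|=n/12$, contrary to Lemma~\ref{lem:move}.

Now let $\tri$ have the fewest tetrahedra among all flipped one-vertex triangulations of $M$, and put $t=|\tri|$. By Claims 1 and 2,
\[
(1+\beta_1)\|M\|<t\le(1+\beta_0/2)\|M\|.
\]
In particular, $t\to\infty$ with $k$, and $t/20\le n/15$. Put $\varepsilon=\beta_1/4$. For large $k$,
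\[
c(M)\le|\std|\le(1+\beta_1/2)\|M\|\le(1-\varepsilon)t,
\]
which is (1).

Consider a sequence of moves of size at most $t/20$ from $\tri$ to a smaller one-vertex triangulation. The last triangulation is not flipped, by the choice of $\tri$. By Claim 3, some triangulation in the sequence is not $\beta_0$--tight. It has more than
\[
(1+\beta_0)\|M\|\ge\frac{1+\beta_0}{1+\beta_0/2}\,t\ge(1+\varepsilon)t
\]
tetrahedra. This proves (2) and the last statement of the theorem.
\end{proof}

\subsection{Consequences}

A single replacement is a sequence of length one. Theorem~\ref{thm:closed} therefore limits what can be learnt about minimality from local replacements of the kind used in \cite{JRT}.

\begin{corollary}
There are $\varepsilon>0$ and arbitrarily large one-vertex triangulations $\tri$ of closed hyperbolic 3--manifolds $M$ with $c(M)\le(1-\varepsilon)|\tri|$, in which no union of at most $|\tri|/20$ tetrahedra can be retriangulated with fewer tetrahedra and no new vertices. \qed
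\end{corollary}

In particular, a simplification procedure for one-vertex triangulations that uses such moves, and never has more than $t+o(t)$ tetrahedra on an input of size $t$, cannot approximate the complexity within a factor $1+\varepsilon$. This holds however long it is allowed to run. By duality, the same is true of the corresponding procedures for special spines.

\begin{remark}
For moves of bounded size, the linear order in Theorem~\ref{thm:cusped} is correct for the two triangulations used. One can change the cubes of colour $0$ one at a time, keeping a layered tetrahedron on each square where the two diagonals disagree. Each step is a move of size eleven. There are $3n/5$ squares, so no triangulation along the way has more than $8n/5$ tetrahedra.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bur} B.\,A. Burton, \emph{Simplification paths in the Pachner graphs of closed orientable 3-manifold triangulations}, arXiv:1110.6080.

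\bibitem{Clo} L. Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. 151 (2003).

\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in: Random walks and geometry, de Gruyter, 2004.

\bibitem{FGGTV} E. Fominykh, S. Garoufalidis, M. Goerner, V. Tarkaev and A. Vesnin, \emph{A census of tetrahedral hyperbolic manifolds}, Exp. Math. 25 (2016).

\bibitem{Fra} S. Francaviglia, \emph{Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds}, Int. Math. Res. Not. (2004).

\bibitem{FFM} S. Francaviglia, R. Frigerio and B. Martelli, \emph{Stable complexity and simplicial volume of manifolds}, J. Topol. 5 (2012).

\bibitem{FKP} D. Futer, E. Kalfagianni and J.\,S. Purcell, \emph{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. 78 (2008).

\bibitem{Hard} \emph{Hard knot diagrams and hard triangulations}, arXiv:2612.08508.

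\bibitem{HS} W. Hobkirk and J. Spreer, \emph{The complexity of $L(3n,1)$}, arXiv:2611.41185.

\bibitem{JR} W. Jaco and J.\,H. Rubinstein, \emph{0-efficient triangulations of 3-manifolds}, J. Differential Geom. 65 (2003).

\bibitem{JRT} W. Jaco, J.\,H. Rubinstein and S. Tillmann, \emph{Minimal triangulations for an infinite family of lens spaces}, J. Topol. 2 (2009); arXiv:0805.2425.

\bibitem{Jun} D. Jungreis, \emph{Chains that realize the Gromov invariant of hyperbolic manifolds}, Ergodic Theory Dynam. Systems 17 (1997).

\bibitem{LP} M. Lackenby and J.\,S. Purcell, \emph{The triangulation complexity of elliptic and sol 3-manifolds}, arXiv:2212.04683.

\bibitem{LN} B. Lishak and A. Nabutovsky, \emph{Sizes of spaces of triangulations of 4-manifolds and balanced presentations of the trivial group}, J. Topol. Anal. 11 (2019).

\bibitem{Lub} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Birkh\"auser, 1994.

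\bibitem{LMS} C. Lunel, A. de Mesmay and J. Spreer, \emph{Hard diagrams of split links}, Proc. Symposium on Computational Geometry, 2025.

\bibitem{Mat} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, second edition, Springer, 2007.

\bibitem{Nab} A. Nabutovsky, \emph{Geometry of the space of triangulations of a compact manifold}, Comm. Math. Phys. 181 (1996).

\bibitem{RST} J.\,H. Rubinstein, H. Segerman and S. Tillmann, \emph{Traversing three-manifold triangulations and spines}, Enseign. Math. 65 (2019).

\bibitem{Sar} P. Sarnak, \emph{The arithmetic and geometry of some hyperbolic three manifolds}, Acta Math. 151 (1983).

\end{thebibliography}

\end{document}
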